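\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand\F{{\mathbb{F}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\poly{{\mathop\textup{poly}}}

\title{Balanced partitions beat exhaustive search for Max-$k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that for every $k$, Max-$k$-SAT with $n$ variables and any number of clauses can be solved deterministically in time $O^*(2^{(1-\varepsilon_k)n})$, where $\varepsilon_k = 2^{-O(\log^2 k)}$. For $k=3$ we obtain $O^*(1.935^n)$, which refutes the Max-3-SAT hypothesis. A smaller exponential saving is possible in polynomial space; for Max-Cut the resulting bound is $O(1.989^n)$. We also count the satisfying assignments of polynomial-size $\mathsf{ACC}^0$ circuits in time $2^{n-n^{1-o(1)}}$. The method grows out of Pratt's reduction from set cover to balanced tripartitioning, but needs no conjecture about tensor rank. We split exponentially many subproblems along different balanced partitions, and recombine all of them at once.
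\end{abstract}

\section{Introduction}

Building on work of Bj\"orklund and Kaski \cite{BK24}, Pratt \cite{Pra24} reduced set cover to the evaluation of a single trilinear form, the balanced tripartitioning tensor. Low asymptotic rank for this tensor would beat the $2^n$ barrier for set cover, and also for several counting problems \cite{BKKN25}. Its rank is now reported to be too large for this purpose (see the account of Liu's lower bound in \cite[Section 1.3]{CMZ26}), although some of the predicted speedups have since been found by other means \cite{Cur26,CMZ26,KKN26}. In this note we use balanced partitions to break the $2^n$ barrier, unconditionally, for a different problem.

\begin{problem}[Max-$k$-SAT]\label{prob:maxsat}
Given $m$ clauses on $n$ Boolean variables, each with at most $k$ literals, find the largest number of them that one assignment satisfies.
\end{problem}

Williams \cite{Wil05} solved Max-2-SAT and Max-Cut in time $2^{\omega n/3+o(n)}$ and exponential space, where $\omega$ is the exponent of matrix multiplication. This left two well-known questions \cite{Wil05,Woe08}. Is any exponential saving possible for $k \ge 3$? Is one possible in polynomial space, even for Max-Cut? A negative answer to the first has served as a hardness assumption in fine-grained complexity.

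\begin{conjecture}[Max-3-SAT Hypothesis, see \cite{LVW18,EFMR24}]\label{conj:m3}
For no $\varepsilon>0$ can Max-3-SAT be solved in time $(2-\varepsilon)^n \cdot \poly(n,m)$.
\end{conjecture}

The difficulty lies in dense instances, which may have $\Theta(n^k)$ clauses. An exponential saving has long been known when $m=O(n)$ \cite{DW06}. For dense instances, the best bounds we know of are randomized time $2^{n-n/\poly(\log n)}$ for $k \in \{3,4\}$ \cite{ACW16}, and $2^{n-n^{1/O(k)}}$ in general \cite{SSTT19}. The recent subexponential algorithms for $k$-SAT of OpenAI and Anthropic do not apply directly. Their underlying counting method, as stated in \cite[Corollary 2.4]{CMZ26}, needs each variable to occur in only $n^{o(1)}$ constraints. The sparsification lemma reduces $k$-SAT to that case, but we know of no such lemma for Max-$k$-SAT.

We answer both questions affirmatively, by solving a more general counting problem.

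\begin{problem}[$k$-ary Partition Function]\label{prob:pf}
Given integer-valued functions $f_1,\ldots,f_m$, each specified by a set of at most $k$ of the variables $x_1,\ldots,x_n$ and a table of its values, compute
\[ Z = \sum_{x \in \{0,1\}^n} \prod_{j=1}^m f_j(x). \]
\end{problem}

We take two things from \cite{Pra24}. The first is to cut a computation into balanced parts that are each cheap to tabulate, so that the only expensive step is the multilinear map that recombines them. The second is that symmetry supplies exponentially many equally good balanced partitions. Pratt uses this freedom to turn a hidden tripartition into a random one, and evaluates the tensor once for each random choice. We instead give a different partition to each of exponentially many subproblems, and let them share \emph{one} recombination. Sharing creates cross terms between different subproblems. However, parts taken from different partitions do not fit together, and this makes the cross terms easier than the original problem.

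\subsection{Background on products and partitions}

Logarithms are to base 2. The notation $O^*(\cdot)$ hides a polynomial in the bit length of the input, which we take to be at least $n$.

\begin{definition}
A \emph{factor} consists of a set of variables, called its \emph{scope}, and an integer for each assignment to the scope. A \emph{product} is a list of factors, which we identify with the function obtained by multiplying them. The \emph{degree} of a product \emph{on} a set $U$ of variables is the largest number of variables of $U$ in the scope of any one factor.
\end{definition}

Multiplying two products means concatenating their lists, so the degree of $XY$ on $U$ is the \emph{maximum} of the degrees of $X$ and $Y$ on $U$. The degree does not increase when we shrink $U$ or substitute values for variables. A product of degree $0$ on $U$ does not depend on $U$. If the degree is at most $1$, then once the other variables are fixed, the sum over all assignments to $U$ factors into $|U|$ sums of two terms and takes polynomial time.

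\begin{definition}\label{def:split}
Let $h \ge 1$ be an integer, and let $\Phi$ be a product of degree less than $2h$ on $U = A \sqcup B$. To \emph{split $\Phi$ along $(A,B)$} is to write $\Phi = XY$, where $X$ consists of the factors with fewer than $h$ variables in $A$, and $Y$ consists of the others.
\end{definition}

Then $X$ has degree less than $h$ on $A$. A factor of $Y$ has at most $(2h-1)-h$ variables in $B$, so $Y$ has degree less than $h$ on $B$.

Now suppose that we want the sum of many such products $\Phi_w$, and that we split each $\Phi_w = X_wY_w$ along its own partition $(A_w,B_w)$ of $U$. All of our algorithms rest on the identity
\begin{equation}\label{eq:main}
\sum_w \Phi_w \;=\; \Big(\sum_w X_w\Big)\Big(\sum_w Y_w\Big) \;-\; \sum_{w \ne w'} X_wY_{w'},
\end{equation}
or on its analogue with more parts. The product $X_wY_{w'}$ has degree less than $h$ on $A_w \cap B_{w'}$. This set is empty when $w=w'$, but it can be made large for all $w \neq w'$. Thus every unwanted term has half the original degree on a large set of variables.

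\subsection{Results}

Applying \eqref{eq:main} recursively gives a saving for every arity.

\begin{theorem}\label{thm:main}
For every $k \ge 2$ there is $\varepsilon_k \in (0,1/2]$ with $\log(1/\varepsilon_k) = O(\log^2 k)$ such that Problem~\ref{prob:pf} can be solved deterministically in time
\[ O^*\big(2^{(1-\varepsilon_k)n}\big). \]
One algorithm works for all $k$, and the hidden polynomial does not depend on $k$.
\end{theorem}

For $k=3$ a single application suffices, together with fast rectangular matrix multiplication.

\begin{theorem}\label{thm:three}
For $k=3$, Problem~\ref{prob:pf} can be solved deterministically in time $O^*(1.935^n)$.
\end{theorem}

Both algorithms store exponentially large tables. This can be avoided at the price of a smaller saving.

\begin{theorem}\label{thm:space}
For every fixed $k\ge 2$ there is $\delta_k>0$ such that Problem~\ref{prob:pf} can be solved deterministically in time $O^*(2^{(1-\delta_k)n})$ and polynomial space. One can take $\delta_2 = 1/123$ and $\log(1/\delta_k) = O(k \log k)$.
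\end{theorem}

\begin{corollary}\label{cor:maxsat}
The bounds in Theorems~\ref{thm:main}--\ref{thm:space} hold for Max-$k$-SAT. In particular, Conjecture~\ref{conj:m3} is false. Moreover, Max-Cut on $n$ vertices can be solved in time $O(1.989^n)$ and polynomial space.
\end{corollary}

Theorem~\ref{thm:main} covers all arities, and its saving decays slowly with $k$. Known reductions therefore carry it to large weights, long clauses, and constant-depth circuits.

\begin{corollary}\label{cor:weights}
For every fixed $k$ there is $\varepsilon>0$ such that Max-$k$-SAT with arbitrary nonnegative integer clause weights, given in binary, can be solved with bounded error in time $O^*((2-\varepsilon)^n)$.
\end{corollary}

\begin{corollary}\label{cor:wide}
Max-SAT with $m$ clauses of unrestricted length can be solved deterministically in time $O^*(2^{(1-\varepsilon)n})$, where $\log(1/\varepsilon) = O((\log\log(m+n))^2)$.
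\end{corollary}

\begin{corollary}\label{cor:acc}
The satisfying assignments of an $n$-input $\mathsf{ACC}^0$ circuit of fixed depth, fixed modulus, and size $2^{\poly(\log n)}$ can be counted deterministically in time $O(2^{(1-\varepsilon)n})$, where $\log(1/\varepsilon) = O((\log\log n)^2)$.
\end{corollary}

On inputs of polynomial size, the last two bounds are $2^{n-n^{1-o(1)}}$. By comparison, the algorithms of \cite{SSTT19} for Max-SAT and of \cite{Wil14} for $\mathsf{ACC}^0$ satisfiability take time $2^{n-n^{\gamma}}$, where $\gamma>0$ is a small constant depending on the class of inputs.

A few remarks on the origins and the limits of the method are in order.

\begin{enumerate}
\item Multiplying sums and then subtracting the unwanted terms is an old idea in matrix multiplication, notably in Pan's trilinear aggregation \cite{Pan78}. Summing over a few variables for all assignments to the others is also the plan of \cite{Wil14,ACW16}. What we add is the use of varying partitions to lower the degree of the unwanted terms.

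\item Pratt recalls that induced matchings in the support of the tripartitioning tensor are the uniquely solvable puzzles of \cite{CKSU05}. These are families of partitions whose parts cannot be reassembled in a new way. Proposition~\ref{prop:code} is a robust version with two parts, in which every wrong reassembly is far from being a partition.

\item The algorithms of Theorems~\ref{thm:main} and~\ref{thm:space} only add, subtract, and multiply table entries, so they work over any commutative ring. They use neither fast matrix multiplication nor any other rank bound. None of our proofs uses the subexponential algorithms for $k$-SAT.

\item Since $\varepsilon_k \to 0$, we do not obtain one saving valid for all $k$. We also obtain no algorithm for the hyperclique problem, to which Max-$k$-SAT reduces \cite{LVW18}. That reduction merges the clauses into a constant number of huge tables, whereas we need to move small factors between $X$ and $Y$ individually.
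\end{enumerate}

\section{Proofs of Theorems~\ref{thm:main}--\ref{thm:space} and their corollaries}

The partitions we need come from the Gilbert--Varshamov argument.

\begin{proposition}\label{prop:code}
For every integer $p \ge 1$ there are sets $S_a \subseteq [10p]$ of size $5p$, indexed by $a \in \{0,1\}^p$, such that $|S_a \setminus S_b| \ge p$ whenever $a \ne b$. After preprocessing in time $2^{6p}\poly(p)$ and space $\poly(p)$, any $S_a$ can be computed in time $\poly(p)$.
\end{proposition}

\begin{proof}
Choose $g_1,\ldots,g_p \in \F_2^{5p}$ in turn, so that $g_i$ has Hamming distance at least $p$ from every vector in the span of $g_1,\ldots,g_{i-1}$. A ball of radius $p$ has at most $2^{5pH(1/5)} < 2^{4p}$ points, where $H$ is the binary entropy function. The span has fewer than $2^p$ points. Hence a suitable $g_i$ exists, and exhaustive search finds it within the stated bounds.

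Every nontrivial linear combination of the $g_i$ has weight at least $p$, so the words $c(a) = \sum_i a_ig_i$ are at pairwise distance at least $p$. Identify $[10p]$ with $[5p] \times \F_2$, and put $S_a = \{(j,c(a)_j) : j \in [5p]\}$. Then $|S_a \setminus S_b|$ is the distance between $c(a)$ and $c(b)$.
\end{proof}

For a string $a$ of length less than $p$, we define $S_a$ by padding $a$ with zeros.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
\[ J = \lceil \log(k+1) \rceil, \qquad r = 2^{J+2}, \qqu K = (20r+4)^J+1, \qquad \varepsilon_k = \frac{1}{rK}. \]
Then $\log(1/\varepsilon_k) = O(J^2)$. If $n<rK$, then $2^n < 2\cdot 2^{(1-\varepsilon_k)n}$ and exhaustive search suffices. Otherwise let $t = r\lfloor n/(rK) \rfloor$, so that $n/(2K) \le t \le n/K$, and let $N = n-t$. For $0 \le i \le J$ define
\[ t_i = 2^i t, \qquad u_i = (10r+2)^{J-i}\, t_J. \]
Observe that $t_0 \le \cdots \le t_J = u_J \le \cdots \le u_0 = (K-1)t \le N$.

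A \emph{batch of level $i$} is a list of at most $2^{t_i}$ products in the last $N$ variables, together with a set $U$ of $u_i$ of these variables on which every product in the list has degree less than $2^{J-i}$. To \emph{solve} a batch is to compute the table of all $2^N$ values of the sum of its products. Substituting each of the $2^t$ assignments to the first $t$ variables into $\prod_j f_j$ gives a batch of level $0$, with any choice of $U$, because $k<2^J$. The entries of its table add up to $Z$. So it is enough to solve this batch, which we do recursively.

In a batch of level $J$, no product depends on $U$. We tabulate their sum on the $2^{N-u_J}$ assignments to the other variables, and copy the results into the full table. This takes $2^{t_J}2^{N-u_J} = 2^N$ evaluations of products.

Consider next a batch of level $i<J$, and put $h = 2^{J-i-1}$ and $p = u_{i+1}$. Label its products $\Phi_w$ by distinct strings $w \in \{0,1\}^{t_i}$. Cut each label into $r$ pieces $w_1,\ldots,w_r$ of length $t_i/r \le p$. Since $|U| = (10r+2)p$, we can write
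\[ U = V_X \sqcup V_Y \sqcup V_1 \sqcup \cdots \sqcup V_r, \qquad |V_X| = |V_Y| = p, \qquad |V_1| = \cdots = |V_r| = 10p. \]
Let $S^{\ell}_a \subseteq V_\ell$ be a copy of the set $S_a$ from Proposition~\ref{prop:code}, and define a balanced partition of $U$ by
\[ A_w = V_X \cup S^1_{w_1} \cup \cdots \cup S^r_{w_r}, \qquad B_w = U \setminus A_w. \]
Split $\Phi_w = X_wY_w$ along $(A_w,B_w)$ as in Definition~\ref{def:split}. We show that the sums on the right side of \eqref{eq:main} can be obtained from batches of level $i+1$.

Every $X_w$ has degree less than $h$ on $V_X \subseteq A_w$, so the $X_w$ form such a batch. Likewise the $Y_w$ form one, using $V_Y \subseteq B_w$. Sort the ordered pairs $w \neq w'$ into groups according to the triple $(\ell,a,b)$, where $\ell$ is the first index with $w_\ell \ne w'_\ell$, and $a = w_\ell$ and $b = w'_\ell$. For every pair in this group,
\[ S^\ell_a \setminus S^\ell_b \;\subseteq\; A_w \cap B_{w'}. \]
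The set on the left has at least $p$ elements and depends only on the group. All the products $X_wY_{w'}$ in the group have degree less than $h$ on it, and there are at most $2^{2t_i} = 2^{t_{i+1}}$ of them. Hence each group is a batch of level $i+1$. We solve all of these batches and combine their tables entry by entry using \eqref{eq:main}.

It remains to bound the running time. A batch of level $i<J$ creates at most $2 + r2^{2t_i/r} \le (r+2)2^{2t_i/r}$ new batches. The number of batches at any one level is therefore at most
\[ \prod_{i=0}^{J-1} (r+2)2^{2t_i/r} \;\le\; (r+2)^J\, 2^{2^{J+1}t/r} \;=\; (r+2)^J\, 2^{t/2} \;\le\; n\,2^{t/2}. \]
A product at level $i$ has at most $2^i m \le nm$ factors, each a restriction of an input factor. Thus all products and all table entries have polynomial bit length.

Charge to each batch the cost of preparing its sub-batches, and the cost of merging its table into that of its parent. Preparation involves at most $2^{t_{i+1}} \le 2^N$ pairs, and the preprocessing of Proposition~\ref{prop:code}, for which $6p \le u_i \le N$. So each batch is charged $O^*(2^N)$, as is each batch of level $J$ for its direct solution. The total is $O^*(2^{N+t/2}) = O^*(2^{n-t/2})$, and $t/2 \ge n/(4K) \ge \varepsilon_k n$.
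\end{proof}

The next proof uses the bound $\alpha > 0.32$ on the dual exponent of matrix multiplication \cite{VXXZ24}. It says that for every $\eta>0$, an $M \times D$ matrix and a $D \times M$ matrix over $\Q$ with $D \le M^{0.32}$ can be multiplied using $O(M^{2+\eta})$ arithmetic operations. The algorithm applies one fixed bilinear algorithm recursively, so on our inputs its intermediate values have polynomial bit length.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We may assume that $n$ is large. Let $t = \lfloor 0.048n \rfloor$ and $v = \lceil 0.15n \rceil$, so that $t \le 0.32v$. Partition the variables into a set $W$ of size $t$, sets $V_1,V_2,V_3$ of size $v$, and a set $V$ of size $N \ge 0.502n-3$. We write $w$ for an assignment to $W$ and $z$ for an assignment to the other $n-t$ variables.

We first choose a set $A_w \subseteq V$ for each $w$. Suppose that these sets are independent and uniformly random. For $w \ne w'$, each element of $V$ lies in $A_w \setminus A_{w'}$ independently with probability $1/4$, so $2^{-|A_w \setminus A_{w'}|}$ has expectation $(7/8)^N$. Hence there is a choice with
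\begin{equation}\label{eq:random}
\sum_{w \ne w'} 2^{-|A_w \setminus A_{w'}|} \;\le\; 4^t (7/8)^N \;=\; O(1),
\end{equation}
where we used $0.502\log(8/7) > 0.096$. The method of conditional expectations finds such a choice in time $O^*(8^t)$. Indeed, there are $2^tN$ bits to fix, and each conditional expectation is a sum of fewer than $4^t$ explicit products over the elements of $V$.

Let $\Theta$ be the product of the factors whose scopes meet all of $V_1,V_2,V_3$. These factors have no variable in $W$ or $V$. For each $w$, substitute $w$ into the remaining factors and divide them into two products. Put a factor in $Y_w$ if its scope meets both $V_1$ and $V_2$, or has at least two variables in $A_w$. Otherwise put it in $X_w$. Because scopes have size at most three, the following statements hold.
\begin{enumerate}
\item[(a)] No factor of $X_w$ meets both $V_1$ and $V_2$, and no factor of $Y_w$ meets both $V_1$ and $V_3$.
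\item[(b)] $X_w$ has degree at most $1$ on $A_w$, and $Y_w$ has degree at most $1$ on $V \setminus A_w$.
\end{enumerate}
By \eqref{eq:main},
\[ Z = \sum_z \Theta(z)\Big(\sum_w X_w(z)\Big)\Big(\sum_w Y_w(z)\Big) - \sum_{w \ne w'} \sum_z \Theta(z)X_w(z)Y_{w'}(z). \]

To tabulate $\sum_w X_w$, fix the coordinates of $z$ outside $V_1 \cup V_2$. By (a) we can write $X_w(z) = P(z_1,w)Q(w,z_2)$, where $z_1$ and $z_2$ are the assignments to $V_1$ and $V_2$. The $2^{2v}$ required values are the entries of the product of the $2^v \times 2^t$ matrix $P$ and the $2^t \times 2^v$ matrix $Q$. Over all choices of the fixed coordinates, this costs $O^*(2^{n-t+\eta v})$. The same argument with $V_3$ in place of $V_2$ tabulates $\sum_w Y_w$. This gives the first term.

By (b), the product $\Theta X_wY_{w'}$ has degree at most $1$ on $A_w \setminus A_{w'}$. Enumerating only the coordinates of $z$ outside this set, we compute its sum in time $O^*(2^{n-t-|A_w \setminus A_{w'}|})$. By \eqref{eq:random}, the entire second term takes time $O^*(2^{n-t})$. Finally, take $\eta = 0.001$ and note that $2^{0.952+0.00015}<1.935$.
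\end{proof}

For polynomial space we cannot share tables between different values of $z$. We instead use $k+1$ parts, each of which ignores one block of the summed variables. This use of $k+1$ blocks is borrowed from the multiparty protocol of H{\aa}stad and Goldmann \cite{HG91}.

\begin{proof}[Proof of Theorem~\ref{thm:space}]
We induct on $k$. For $k=1$ the problem takes polynomial time, and we set $\delta_1=1$. For $k \ge 2$ define
\[ c = \lceil k^2/\delta_{k-1} \rceil, \qquad \frac{1}{\delta_k} = (k+1) + 5k(k+1)c, \qquad t = \lfloor \delta_k n \rfloor, \qquad p = ct. \]
This gives $\delta_2 = 1/123$ and $\log(1/\delta_k) = O(k\log k)$. We may assume that $t \ge 1$. There are enough variables to choose pairwise disjoint \emph{blocks} $W_0,\ldots,W_k$ of size $t$ and \emph{regions} $V_{ij}$ of size $10p$, for $0 \le i<j \le k$. Let $W$ be the union of the blocks, and write $z$ for an assignment to the variables outside $W$. Identify each region with $[10p]$ and apply Proposition~\ref{prop:code}. Its preprocessing takes polynomial space and time $O^*(2^{6p}) \le O^*(2^{n-t})$.

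For a string $a$ of length $(k-1)t \le p$, divide the factors whose scope is a nonempty subset of $V_{ij}$ into two products. Let $Y_{ij}^a$ consist of those with scope contained in $S_a$, and let $X_{ij}^a$ consist of the rest. Every factor not of this kind for any region misses at least one of the $k+1$ blocks. Let $\Psi_i$ be the product of those for which $W_i$ is the first block missed.

Let $y_i$ range over the assignments to $W \setminus W_i$. For $j \ne i$, let $y_i^j$ be the restriction of $y_i$ to $W \setminus (W_i \cup W_j)$. Define
\[ F_i(y_i,z) = \Psi_i(y_i,z) \prod_{j>i} X_{ij}^{y_i^j}(z) \prod_{j<i} Y_{ji}^{y_i^j}(z). \]
Call $(y_0,\ldots,y_k)$ \emph{consistent} if $y_i^j = y_j^i$ for all $i<j$. Consistent tuples correspond bijectively to assignments $w$ to $W$. For such a tuple, every input factor occurs exactly once in $\prod_i F_i(y_i,z)$, and is evaluated at $(w,z)$. Therefore
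\[ Z = \sum_z \prod_{i=0}^k \Big( \sum_{y_i} F_i(y_i,z) \Big) \;-\; \sum_{(y_0,\ldots,y_k) \text{ inconsistent}} \ \sum_z \prod_{i=0}^k F_i(y_i,z). \]
Direct evaluation of the first term takes time $O^*(2^{n-(k+1)t}2^{kt}) = O^*(2^{n-t})$.

Fix an inconsistent tuple, and pick $i<j$ such that $a = y_i^j$ and $b = y_j^i$ differ. Let $U \subseteq V_{ij}$ consist of $p$ elements of $S_a \setminus S_b$. We claim that the product has degree at most $k-1$ on $U$. A factor with $k$ variables in $U$ has its whole scope in $U$, so it could occur only in $X_{ij}^a$ or $Y_{ij}^b$. The first is excluded because $U \subseteq S_a$, and the second because $U \cap S_b = \emptyset$.

We can thus enumerate the coordinates of $z$ outside $U$, and sum over $U$ using the algorithm for arity $k-1$. There are at most $2^{k(k+1)t}$ tuples. Up to a polynomial factor, the second term therefore takes time
\[ 2^{k(k+1)t} \cdot 2^{n-(k+1)t-p} \cdot 2^{(1-\delta_{k-1})p} \;=\; 2^{n+(k^2-1)t-\delta_{k-1}p} \;\le\; 2^{n-t}. \]
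Every sum is accumulated one term at a time and the recursion has depth less than $k$, so the space is polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maxsat}]
Let $g_1,\ldots,g_m$ be nonnegative integer functions of at most $k$ variables each. Put $\xi = 2^{n+1}$ and $f_j = \xi^{g_j}$. Then
\begin{equation}\label{eq:digits}
Z = \sum_{s \ge 0} N_s\, \xi^s, \qquad N_s = \Big|\Big\{x : \sum_j g_j(x) = s\Big\}\Big|.
\end{equation}
Since $N_s<\xi$, the numbers $N_s$ are the digits of $Z$ in base $\xi$. For Max-$k$-SAT, let $g_j$ indicate that the $j$th clause is satisfied. For Max-Cut, let it indicate that the $j$th edge is cut, and note that $2^{122/123}<1.989$.
\end{proof}

The next proof combines two known devices. One reduces optimization to a few exact queries \cite{NLZ12}. The other trades large weights for larger arity by summing squares \cite{ALW14,ABDN18}.

\begin{proof}[Proof of Corollary~\ref{cor:weights}]
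Let $L$ be the input length, and let $\delta \in (0,1)$ be a constant to be chosen. We may assume that $n$ is large and that $L \le 2^{\delta n/2}$, as otherwise exhaustive search takes time $\poly(L)$. Let $C_j$ be the indicator of the $j$th clause and $\lambda_j$ its weight. Put $P_i = \sum_j \lfloor \lambda_j/2^i \rfloor C_j$. Then $P_L = 0$ and $2P_{i+1} \le P_i \le 2P_{i+1}+m$. So $\max P_{i+1}$ leaves only $m+1$ candidates for $\max P_i$. We can therefore find $\max P_0$ with $O(L^2)$ queries that ask whether a function $P = \sum_j \mu_jC_j$ takes a value $s$. All the numbers involved have $O(L)$ bits.

To answer a query, choose $D = \lceil 8/\delta \rceil$ primes $q_1,\ldots,q_D \le 2^{\delta n}$ independently and uniformly. We test whether some $x$ has $P(x) \equiv s$ modulo all of them. If $P(x) \ne s$, then $P(x)-s$ has $O(L)$ prime factors, so each $q_\ell$ divides it with probability $O(Ln2^{-\delta n}) \le 2^{-\delta n/4}$. A union bound over $x$ shows that the test errs with probability at most $2^{-n}$. The probability of an error in any query is thus $o(1)$.

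Let $R_\ell = \sum_j (\mu_j \bmod q_\ell)C_j - (s \bmod q_\ell)$. An assignment $x$ satisfies all the congruences if and only if
\[ \sum_{\ell=1}^D \big(R_\ell(x) - c_\ell q_\ell\big)^2 = 0 \qquad \text{for some } (c_1,\ldots,c_D) \in \{0,\ldots,m\}^D. \]
Try each of the $(m+1)^D$ tuples. Expanding the left side gives $O(m^2)$ integer functions of at most $2k$ variables each, bounded in absolute value by $2^{2\delta n}\poly(L)$. After adding constants to make them nonnegative, \eqref{eq:digits} reduces the test to an instance of Problem~\ref{prob:pf} of arity $2k$ and length $2^{2\delta n}\poly(L)$. If the polynomial hidden in Theorem~\ref{thm:main} has degree $e \ge 1$, the total time is $2^{(1-\varepsilon_{2k}+2e\delta)n}\poly(L)$. Choose $\delta = \varepsilon_{2k}/(4e)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wide}]
We apply Schuler's width reduction \cite{Sch05} to the sum \eqref{eq:digits}, keeping long clauses as clauses until they are eliminated. Let $k = \lceil 2\log(m+n) \rceil + 2$. Replace clauses that are already satisfied or tautological by the constant factor $\xi$. While some clause has more than $k$ distinct unassigned literals, choose $k$ of them and write the current sum as the sum of two branches. In the first, at least one chosen literal is true, and we replace the clause by the $k$-ary factor that equals $\xi$ in this event and $0$ otherwise. In the second, all chosen literals are false, and we substitute these values everywhere.

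A path in the branching tree has at most $m$ steps of the first kind and at most $n/k$ of the second. Hence there are at most $(m+n)^j$ leaves reached by exactly $j$ steps of the second kind. Each such leaf is an instance of Problem~\ref{prob:pf} with arity at most $k$, with $n-jk$ variables, and with tables of polynomial size. By Theorem~\ref{thm:main} and $\varepsilon_k \le 1/2$, the total time is at most a polynomial times
\[ \sum_{j \ge 0} (m+n)^j\, 2^{(1-\varepsilon_k)(n-jk)} \;\le\; 2^{(1-\varepsilon_k)n} \sum_{j \ge 0} \big((m+n)2^{-k/2}\big)^j \;\le\; 2 \cdot 2^{(1-\varepsilon_k)n}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:acc}]
We use the theorem of Beigel and Tarui \cite{BT94}, in the algorithmic form given in \cite{Wil14}. From an $\mathsf{ACC}^0$ circuit of fixed depth, fixed modulus, and size $S \ge n$, one can compute in deterministic time $2^{\poly(\log S)}$ conjunctions $g_1,\ldots,g_m$, each of at most $\poly(\log S)$ literals, and the table of a Boolean function $\theta$ on $\{0,\ldots,m\}$, such that the circuit computes $\theta(\sum_j g_j(x))$.

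For $S = 2^{\poly(\log n)}$, the corresponding instance \eqref{eq:digits} has arity $k = \poly(\log n)$ and length $2^{\poly(\log n)}$. Solve it by Theorem~\ref{thm:main} and output $\sum_s \theta(s)N_s$. Since $\varepsilon_k n = n^{1-o(1)}$, the quasipolynomial overhead is absorbed by taking $\varepsilon = \varepsilon_k/2$.
\end{proof}

\begin{thebibliography}{VXXZ24}

\bibitem[ABDN18]{ABDN18} A.~Abboud, K.~Bringmann, H.~Dell, and J.~Nederlof, \emph{More consequences of falsifying SETH and the orthogonal vectors conjecture}, STOC 2018.

\bibitem[ACW16]{ACW16} J.~Alman, T.~M. Chan, and R.~Williams, \emph{Polynomial representations of threshold functions and algorithmic applications}, FOCS 2016.

\bibitem[ALW14]{ALW14} A.~Abboud, K.~Lewi, and R.~Williams, \emph{Losing weight by gaining edges}, ESA 2014.

\bibitem[BK24]{BK24} A.~Bj\"orklund and P.~Kaski, \emph{The asymptotic rank conjecture and the set cover conjecture are not both true}, STOC 2024.

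\bibitem[BKKN25]{BKKN25} A.~Bj\"orklund, P.~Kaski, T.~Koana, and J.~Nederlof, \emph{Kronecker scaling of tensors with applications to arithmetic circuits and algorithms}, arXiv:2504.05772, 2025.

\bibitem[BT94]{BT94} R.~Beigel and J.~Tarui, \emph{On ACC}, Computational Complexity \textbf{4} (1994).

\bibitem[CKSU05]{CKSU05} H.~Cohn, R.~Kleinberg, B.~Szegedy, and C.~Umans, \emph{Group-theoretic algorithms for matrix multiplication}, FOCS 2005.

\bibitem[CMZ26]{CMZ26} L.~Chen, Y.~Mao, and G.~Zhang, \emph{Refuting the set cover conjecture via decision sparsification}, arXiv:2612.05587, 2026.

\bibitem[Cur26]{Cur26} R.~Curticapean, \emph{Get permanent results faster by counting stars}, arXiv:2611.03636, 2026.

\bibitem[DW06]{DW06} E.~Dantsin and A.~Wolpert, \emph{MAX-SAT for formulas with constant clause density can be solved faster than in $O(2^n)$ time}, SAT 2006.

\bibitem[EFMR24]{EFMR24} B.~C. Esmer, J.~Focke, D.~Marx, and P.~Rz\k{a}\.{z}ewski, \emph{Fundamental problems on bounded-treewidth graphs: the real source of hardness}, ICALP 2024.

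\bibitem[HG91]{HG91} J.~H{\aa}stad and M.~Goldmann, \emph{On the power of small-depth threshold circuits}, Computational Complexity \textbf{1} (1991).

\bibitem[KKN26]{KKN26} T.~Koana, S.~Kumabe, and J.~Nederlof, \emph{Subexponential-time algorithms for $k$-set cover and Hamiltonicity via containers}, arXiv:2612.05927, 2026.

\bibitem[LVW18]{LVW18} A.~Lincoln, V.~Vassilevska~Williams, and R.~Williams, \emph{Tight hardness for shortest cycles and paths in sparse graphs}, SODA 2018.

\bibitem[NLZ12]{NLZ12} J.~Nederlof, E.~J. van Leeuwen, and R.~van der Zwaan, \emph{Reducing a target interval to a few exact queries}, MFCS 2012.

\bibitem[Pan78]{Pan78} V.~Ya. Pan, \emph{Strassen's algorithm is not optimal}, FOCS 1978.

\bibitem[Pra24]{Pra24} K.~Pratt, \emph{A stronger connection between the asymptotic rank conjecture and the set cover conjecture}, STOC 2024.

\bibitem[Sch05]{Sch05} R.~Schuler, \emph{An algorithm for the satisfiability problem of formulas in conjunctive normal form}, Journal of Algorithms \textbf{54} (2005).

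\bibitem[SSTT19]{SSTT19} T.~Sakai, K.~Seto, S.~Tamaki, and J.~Teruyama, \emph{Bounded depth circuits with weighted symmetric gates: satisfiability, lower bounds and compression}, Journal of Computer and System Sciences \textbf{105} (2019).

\bibitem[VXXZ24]{VXXZ24} V.~Vassilevska~Williams, Y.~Xu, Z.~Xu, and R.~Zhou, \emph{New bounds for matrix multiplication: from alpha to omega}, SODA 2024.

\bibitem[Wil05]{Wil05} R.~Williams, \emph{A new algorithm for optimal 2-constraint satisfaction and its implications}, Theoretical Computer Science \textbf{348} (2005).

\bibitem[Wil14]{Wil14} R.~Williams, \emph{Nonuniform ACC circuit lower bounds}, Journal of the ACM \textbf{61} (2014).

\bibitem[Woe08]{Woe08} G.~J. Woeginger, \emph{Open problems around exact algorithms}, Discrete Applied Mathematics \textbf{156} (2008).

\end{thebibliography}

\end{document}
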